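# Optimal single-tree cut approximators and near-optimal tree flow sparsifiers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every capacitated undirected graph on $n$ vertices has a single tree that approximates all of its cuts within a factor $O(\log n)$. This is optimal, even for series-parallel graphs. We also give a deterministic polynomial-time algorithm that finds a single tree approximating all multicommodity flows within $O(\log n\log\log n)$. The best previous bound for flows, even for existence, was $O(\log^2 n\log\log n)$, proved in 2003. For graphs excluding a fixed minor, the algorithm achieves the optimal factor $O(\log n)$.

## 1. Introduction

Let $G=(V,E,c)$ be an undirected graph with $n$ vertices and positive capacities. Write $\delta_G(U)$ for the total capacity of the edges leaving $U\subseteq V$. Let $T$ be a capacitated tree with $V\subseteq V(T)$, and let $\operatorname{mincut}_T(U)$ be the least capacity of a cut of $T$ separating $U$ from $V\setminus U$.

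* $T$ has **cut quality** $q$ if $\delta_G(U)\le \operatorname{mincut}_T(U)\le q\,\delta_G(U)$ for all $U\subseteq V$.
* $T$ has **flow quality** $q$ if every multicommodity demand on $V$ that is routable in $G$ is routable in $T$, and every such demand that is routable in $T$ is routable in $G$ with congestion $q$. Routings are fractional.

Flow quality $q$ implies cut quality $q$.

Naves, Shepherd and Xia [NSX] proved that outerplanar graphs have trees of constant cut quality, and used them to approximate maximum weight disjoint paths. As they explain, such throughput problems call for a single tree. Räcke's optimal $O(\log n)$ approximation by a distribution of trees [R08] does not suffice, because a set of requests that fits in one tree of the distribution may be far from routable in $G$. This leads to the basic question of how well one tree can approximate an arbitrary graph.

### Previous results

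Räcke [R02] proved that flow quality $O(\log^3 n)$ is always possible. Polynomial-time constructions followed in [BKR, HHR]. The bound $O(\log^2 n\log\log n)$ of Harrelson, Hildrum and Rao [HHR] has remained the best known for flows. Räcke and Shah [RS] obtained better bounds for cuts. Grids give a lower bound of $\Omega(\log n)$ (see [MMVW, BL] and the discussion in [BJS]).

Recently Bansal, Jambulapati and Saranurak [BJS] obtained overhead $\log^{1+o(1)}n$ for flow-expander decomposition, a one-level relative of our problem. Anand [A] improved this to $O(\log n\log\log n)$. Constructing a tree of flow quality $\log^{1+o(1)}n$ in polynomial time is posed as an open problem in [BJS].

### New results

**Theorem 1.** Every capacitated graph on $n$ vertices has a tree of cut quality $O(\log n)$.

**Theorem 2.** There is a deterministic polynomial-time algorithm that, given a graph with rational capacities, finds a tree of flow quality $O(\log n\log\log n)$. For $K_h$-minor-free graphs with $h$ fixed, flow quality $O_h(\log n)$ can be achieved in polynomial time.

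None of these bounds depends on the capacities.

| Setting | Best previous bound | This paper |
|---|---|---|
| Cuts, existence | $O(\log n\log\log n)$ [RS] | $O(\log n)$ |
| Cuts, polynomial time | $O(\log^{3/2} n\log\log n)$ [RS] | $O(\log n\log\log n)$ |
| Flows, existence or polynomial time | $O(\log^2 n\log\log n)$ [HHR] | $O(\log n\log\log n)$ |
| Flows in planar graphs, polynomial time | $O(\log n\log\log n)$ [HHR] | $O(\log n)$ |

The lower bound in every row is $\Omega(\log n)$. We include a short proof that it holds already at treewidth two, so the constant bound of [NSX] does not extend from outerplanar to series-parallel graphs.

**Proposition 3.** For infinitely many $n$ there is a unit-capacity series-parallel graph on $n$ vertices for which every tree has cut quality at least $1+\frac14\log_2 n$.

### The idea

By duality, it suffices to place the tree nodes in any given metric on $V$ so that the tree is not much longer than $G$. Earlier constructions control how well linked the boundary of each cluster is, and lose quality in maintaining this control. We impose no such condition.

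Instead, every cluster carries a measure whose mass bounds its boundary capacity. Children inherit the measure, and mass is only ever added. In the analysis, each cluster is placed at a *lazy median* of its measure: it moves away from its parent only when the decrease in median cost pays for the move. The length of the tree then telescopes, and each unit of mass is paid for once, when it is added.

A local search ensures that newly added mass is cheap. If a cluster has no suitable partition, we instead increase the measure of its heavy part by a constant factor. One potential function controls both operations.

Several ingredients have precedents. Local search for well-linked separators goes back to [R02, BKR, HHR]. The lazy median resembles rules for online page migration [BCI]. Lemma 5(b) trades the cost of a partition against the size of its parts, as in [BKS, BJS] and Anand's fine-grained flow–cut gap [A]. We need a particular two-level form of this trade-off, and prove it using the random assignment of [CKR] and Seymour's doubly exponential scales [S].

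## 2. Preliminaries

We assume that $G$ is simple and connected and that $n\ge2$. Parallel edges can be merged, and trees for different components can be joined by edges of capacity zero.

Let $H$ be a capacitated graph with $V(H)\subseteq V$. If $Q$ is a partition of a set $Z\subseteq V(H)$, then $\operatorname{cut}_H(Q)$ is the capacity of the edges inside $Z$ that join different parts. A *weighting* is a nonnegative function $w$ on a subset of $V$, extended by zero. Its total is $|w|$. For a pseudometric $d$ on $V$ and $x\in V$, put
$$
\operatorname{vol}_H(d)=\sum_{uv\in E(H)}c_H(uv)\,d(u,v),\qquad
\operatorname{cost}_d(w,x)=\sum_v w(v)\,d(v,x),
$$
$$
\operatorname{spread}_d(w)=\sum_{(u,v)\in V\times V}w(u)w(v)\,d(u,v).
$$

We treat two cases together.

* In the **flow case**, $\mathcal D$ is the set of all pseudometrics on $V$.
* In the **cut case**, $\mathcal D$ is the set of cut pseudometrics $d_U(u,v)=|\mathbf 1_U(u)-\mathbf 1_U(v)|$. Note that $\operatorname{vol}_G(d_U)=\delta_G(U)$.

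A *hierarchy* is a rooted tree whose nodes are labelled by nonempty subsets of $V$. The root is $V$, the children of a node partition it, and the leaves are the singletons, which we identify with the vertices. We refer to nodes by their labels, although a node may have a single child with the same label. The edge from a node $X$ to its parent $p(X)$ has capacity $\delta_G(X)$.

**Lemma 4.** Let $T$ be a hierarchy. Suppose that for every $d\in\mathcal D$ there are points $z_X\in V$, one for each node $X$, with $z_{\{v\}}=v$ at the leaves and
$$
\sum_{X\ne \text{root}}\delta_G(X)\,d(z_X,z_{p(X)})\le q\operatorname{vol}_G(d).\tag{1}
$$
Then $T$ has cut quality $q$ in the cut case, and flow quality $q$ in the flow case.

*Proof.* A demand routable in $G$ sends at most $\delta_G(X)$ across each set $X$, so it is routable in $T$. Applying this to the demand formed by the edges of $G$ gives $\operatorname{mincut}_T(U)\ge\delta_G(U)$.

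In the cut case, take $d=d_U$. The nodes $X$ with $z_X\in U$ define a cut of $T$ separating $U$ from $V\setminus U$. By (1), its capacity is at most $q\,\delta_G(U)$.

In the flow case, let $D$ be routable in $T$. The triangle inequality along tree paths and (1) give
$$\sum_{\{u,v\}}D(u,v)\,d(u,v)\le q\operatorname{vol}_G(d)$$
for every pseudometric $d$. By linear programming duality, this is equivalent to $D$ being routable in $G$ with congestion $q$. ∎

## 3. Linked weightings and cheap splits

In this section $H$ is a subgraph of $G$ with arbitrary nonnegative capacities, $w$ is a weighting on $V(H)$, and $|V(H)|\le N\le n$.

Call $w$ **$\kappa$-linked** in $H$ if
$$\operatorname{spread}_d(w)\le\kappa\,|w|\operatorname{vol}_H(d)\qquad\text{for all }d\in\mathcal D.$$
By averaging, for each $d\in\mathcal D$ there is then a vertex $x$ with $\operatorname{cost}_d(w,x)\le\kappa\operatorname{vol}_H(d)$.

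An **$N$-split** of $H$ is a triple $(Z,Q,t)$, where $\emptyset\ne Z\subseteq V(H)$, $t\ge1$ is an integer, and $Q$ partitions $Z$ into parts of at most $2^{-t}N$ vertices. Necessarily $t\le\log_2N$. The split is **cheap** for $w$ if $w(Z)>0$ and
$$
\delta_H(Z)+\frac{\operatorname{cut}_H(Q)}{t}\le\frac{w(Z)}4 .
$$

Call $U\subseteq V(H)$ a *sparse cut* if $m=\min\{w(U),w(V(H)\setminus U)\}$ is positive and $\delta_H(U)\le m/4$. A sparse cut gives a cheap split: let $Z$ be the side with fewer vertices, $Q=\{Z\}$ and $t=1$.

Let $L=O(\log\log n)$ be the least positive integer with $n\le 2^{2^L}$.

**Lemma 5.** If $w$ is not $\kappa$-linked in $H$, then $H$ has a cheap $N$-split, where

* **(a)** $\kappa=8$ in the cut case;
* **(b)** $\kappa=512L$ in the flow case;
* **(c)** $\kappa=O_h(1)$ in the flow case, if $G$ is $K_h$-minor-free.

In (b) and (c), one can in polynomial time either verify that $w$ is $\kappa$-linked or find a cheap split.

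For (b) we use an additive version of the partition of Călinescu, Karloff and Rabani [CKR].

**Lemma 6.** Let $d$ be a pseudometric, $\theta>0$, $t\ge 1$, and $\emptyset\neq S\subseteq V(H)$ with $|S|\le2^{2t}$. In deterministic polynomial time one can find $f:V(H)\to S$ such that

* $d(v,f(v))\le d(v,S)+\theta$ for all $v$, and
* the edges $uv$ with $f(u)\ne f(v)$ have total capacity at most $6t\operatorname{vol}_H(d)/\theta$.

*Proof.* Put $h_v(x)=d(v,x)-d(v,S)$, so that $|h_u(x)-h_v(x)|\le2d(u,v)$. Choose $r\in[0,\theta]$ and an ordering of $S$, uniformly and independently. Let $f(v)$ be the first element of the nonempty set $A_v=\{x\in S:h_v(x)\le r\}$. The first property holds.

Given $r$, the probability that $f(u)\neq f(v)$ is $|A_u\triangle A_v|/|A_u\cup A_v|$. List $S$ as $x_1,x_2,\dots$ in nondecreasing order of $\min\{h_u,h_v\}$. The event $x_i\in A_u\triangle A_v$ has probability at most $2d(u,v)/\theta$, and it implies $|A_u\cup A_v|\ge i$. Hence
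$$
\Pr[f(u)\ne f(v)]\le\frac{2d(u,v)}\theta\,(1+\ln|S|)\le\frac{6t\,d(u,v)}{\theta}.
$$
So the second property holds in expectation. To derandomize, try the polynomially many relevant values of $r$, and fix the ordering one element at a time by conditional expectations. The displayed ratio remains the conditional probability for any edge with both ends unassigned. ∎

*Proof of Lemma 5.* **(a)** Some $U\subseteq V(H)$ satisfies
$$8|w|\,\delta_H(U)<2\,w(U)\,w(V(H)\setminus U).$$
This $U$ is a sparse cut.

In the flow case, linkedness is tested by a linear program over the pseudometrics $d\le1$. If the test fails, we obtain $d$ with $\operatorname{spread}_d(w)>\kappa|w|\operatorname{vol}_H(d)$.

**(c)** We use the flow–cut theorem for product demands in minor-free graphs ([KPR]; see also [Ra]). It gives a constant $\gamma=\gamma(h)$ and a polynomial-time algorithm that finds a set $U$ with $\operatorname{spread}_{d_U}(w)>0$ and
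$$\frac{\delta_H(U)}{\operatorname{spread}_{d_U}(w)}\le\gamma\,\frac{\operatorname{vol}_H(d)}{\operatorname{spread}_d(w)}.$$
With $\kappa=8\gamma$, the set $U$ is a sparse cut as in (a).

**(b)** Put $W=|w|$ and $\theta=\operatorname{spread}_d(w)/(8LW^2)>0$. The triangle inequality gives $\operatorname{spread}_d(w)\le2W\operatorname{cost}_d(w,x)$ for every $x$. Therefore
$$
\operatorname{cost}_d(w,x)\ge4L\theta W\quad\text{for all }x,\qquad\text{and}\qquad\operatorname{vol}_H(d)<\frac{\theta W}{64}.\tag{2}
$$

We construct nonempty sets $V(H)=S_L\supseteq S_{L-1}\supseteq\dots\supseteq S_0$ with $|S_j|\le2^{2^j}$. Given $S_{j+1}$, apply Lemma 6 with $t=2^j$ to obtain $f_j:V(H)\to S_{j+1}$. Call a cell $f_j^{-1}(x)$ *big* if it has more than $2^{-t}N$ vertices. There are fewer than $2^t$ big cells. Let $S_j$ consist of their centres $x$, or of one arbitrary element of $S_{j+1}$ if no cell is big. In particular $|S_0|=1$.

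The functions $g_j(v)=d(v,S_j)-d(v,S_{j+1})$ on $V(H)$ are nonnegative and sum to $d(v,S_0)$. By (2), some $j$ satisfies
$$\sum_v w(v)g_j(v)\ge4\theta W.$$
Fix this $j$, and put $t=2^j$ and $Z_r=\{v:g_j(v)>r\}$. Since $g_j$ is $2$-Lipschitz,
$$
\int_0^\infty\delta_H(Z_r)\,dr\le2\operatorname{vol}_H(d).\tag{3}
$$
If $v$ lies in a big cell of $f_j$, then $f_j(v)\in S_j$, and so $g_j(v)\le\theta$. Thus $Z_r$ meets no big cell when $r\ge\theta$.

*Case 1: $w(Z_{2\theta})\ge W/2$.* By (3), some $r\in[\theta,2\theta]$ has $\delta_H(Z_r)\le2\operatorname{vol}_H(d)/\theta$. Let $Q$ be the partition of $Z_r$ induced by the cells of $f_j$. Then $(Z_r,Q,t)$ is an $N$-split, and it is cheap because
$$
\delta_H(Z_r)+\frac{\operatorname{cut}_H(Q)}t\le\frac{8\operatorname{vol}_H(d)}\theta<\frac W8\le\frac{w(Z_r)}4 .
$$

*Case 2: $w(Z_{2\theta})<W/2$.* We have
$$\int_{2\theta}^\infty w(Z_r)\,dr\ge\sum_vw(v)\bigl(g_j(v)-2\theta\bigr)\ge2\theta W.$$
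By (2) and (3), some $r\ge2\theta$ has $\delta_H(Z_r)<w(Z_r)/4$. Since $w(Z_r)<W/2$, this is a sparse cut.

There are at most $n$ distinct nonempty sets $Z_r$, so we can try them all. ∎

From now on, fix one of the three settings of Lemma 5 and its value of $\kappa$. We construct a hierarchy satisfying (1) with $q=O(\kappa\log n)$.

## 4. Partitioning one cluster

In this section, $H$ is a subgraph of $G$ with arbitrary nonnegative capacities on a set $C$ of $N\ge2$ vertices. We are also given a positive weighting $\mu$ on $C$. Put
$$M=|\mu|,\qquad\varepsilon=\tfrac1{12},\qquad\kappa'=9\kappa+32.$$
A set $X\subseteq C$ is **heavy** if $\mu(X)>\frac23M$, and **light** otherwise. No two heavy sets are disjoint.

A point $z\in V$ is a **near-median** of $\mu$ for $d$ if
$$
\operatorname{cost}_d(\mu,z)\le\operatorname{cost}_d(\mu,x)+\frac M6\,d(x,z)\qquad\text{for all }x\in V.\tag{4}
$$
Every minimizer of $\operatorname{cost}_d(\mu,\cdot)$ is a near-median.

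Let $H'$ be an induced subgraph of $H$. A weighting $w$ on $V(H')$ is **anchored** in $H'$ if
$$\operatorname{cost}_d(w,z)\le\kappa'\operatorname{vol}_{H'}(d)$$
for every $d\in\mathcal D$ and every near-median $z$ of $\mu$ for $d$.

**Lemma 7.** For any weighting $w$ on $V(H')$, at least one of the following holds.

1. $w$ is anchored in $H'$.
2. $H'$ has an $N$-split $(Z,Q,t)$ that is cheap for $w$.
3. There is a light set $Z\subseteq V(H')$ with $\delta_{H'}(Z)<w(Z)/4$.

A valid outcome can be found with one application of Lemma 5 and one maximum flow computation.

*Proof.* Assume $W=|w|>0$. By Lemma 5, we may also assume that $w$ is $\kappa$-linked in $H'$. Put $\lambda=3W/(2M)$. Consider the single-commodity flow problem in $H'$ in which each vertex $v$ supplies $w(v)$, each vertex $v$ can absorb $\lambda\mu(v)$, and the edge capacities are multiplied by $4$.

If the supply cannot all be routed, the max-flow min-cut theorem gives a set $Z$ with
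$$4\delta_{H'}(Z)+\lambda\mu(Z)<w(Z)\le W.$$
Then $\mu(Z)<\frac23M$, and outcome 3 holds.

Otherwise the flow moves $w$ to a weighting $\pi\le\lambda\mu$ with $|\pi|=W$. Fix $d\in\mathcal D$ and a near-median $z$. Choose $x$ with $\operatorname{cost}_d(w,x)\le\kappa\operatorname{vol}_{H'}(d)$. Decomposing the flow into paths shows that
$$\operatorname{cost}_d(\pi,x)\le(\kappa+4)\operatorname{vol}_{H'}(d).$$

Write $\lambda\mu=\pi+\pi'$, where $|\pi'|=W/2$. On $\pi$, use the bound $d(v,z)-d(v,x)\ge d(x,z)-2d(v,x)$. On $\pi'$, use $d(v,z)-d(v,x)\ge-d(x,z)$. Multiplying (4) by $\lambda$, we get
$$
\frac W4\,d(x,z)\ \ge\ \lambda\bigl(\operatorname{cost}_d(\mu,z)-\operatorname{cost}_d(\mu,x)\bigr)\ \ge\ \frac W2\,d(x,z)-2\operatorname{cost}_d(\pi,x).
$$
Hence $W d(x,z)\le8\operatorname{cost}_d(\pi,x)$, and
$$\operatorname{cost}_d(w,z)\le\operatorname{cost}_d(w,x)+Wd(x,z)\le(9\kappa+32)\operatorname{vol}_{H'}(d).$$
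So outcome 1 holds. ∎

A **configuration** is a partition $P$ of $C$ in which the heavy part $Y$, if there is one, is marked in one of two ways:

* $Y$ is **boosted**; or
* $Y$ is **shattered**, and comes with an $N$-split $(Y,Q,t)$, not necessarily cheap.

A configuration defines two weightings $a$ and $b$. The value $a(v)$ is the capacity in $H$ of the edges from $v$ to other parts of $P$. For $v\in Y$,
$$
b(v)=\begin{cases}
\varepsilon\mu(v)&\text{if $Y$ is boosted,}\\[2pt]
\frac1t\cdot(\text{capacity in $H$ from $v$ to other parts of }Q)&\text{if $Y$ is shattered.}
\end{cases}
$$
Outside $Y$ we put $b=0$. If there is no heavy part, we take $Y=\emptyset$.

**Lemma 8.** There is a configuration with $|a|+|b|\le\varepsilon M$ in which $a$ is anchored in $H$ and $b$ is anchored in $H[Y]$.

*Proof.* Let $\Phi=|a|+|b|$. Start with $P=\{C\}$ and $C$ boosted, so that $\Phi=\varepsilon M$. Apply Lemma 7 to $(H',w)=(H,a)$ and to $(H',w)=(H[Y],b)$. If both give outcome 1, stop.

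Otherwise one of them gives a set $Z$. In outcome 2, denote the split by $(Z,Q',t')$ and put $s=\operatorname{cut}_H(Q')/t'$. In outcome 3, put $s=0$. In both outcomes,
$$w(Z)>0\qquad\text{and}\qquad\delta_{H'}(Z)+s\le w(Z)/4.$$

Remove the vertices of $Z$ from their parts of $P$, discard empty parts, and make $Z$ a new part. Assign the mark as follows.

* If $Z$ is heavy, it came from outcome 2. Mark it shattered by $(Z,Q',t')$.
* If $Z$ is light, only $Y\setminus Z$ can be heavy. If it is, it keeps the mark of $Y$. In the shattered case, restrict $Q$ and keep $t$.

Let $a',b'$ be the new weightings. If $Z$ is heavy, then $|b'|=2s$. If $Z$ is light, then $b'\le b$ and $b'$ vanishes on $Z$. In either event,
$$|b'|\le|b|-b(Z)+2s .$$

If $Z$ came from $(H,a)$, then every edge cut by the new partition either leaves $Z$, or was already cut and has both ends outside $Z$. Thus
$$|a'|\le|a|-a(Z)+2\delta_H(Z).$$
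If $Z$ came from $(H[Y],b)$, then $Z\subseteq Y$, and
$$|a'|=|a|+2\delta_{H[Y]}(Z).$$
In both cases the new value of $\Phi$ is at most
$$
\Phi-w(Z)+2\bigl(\delta_{H'}(Z)+s\bigr)\le\Phi-\frac{w(Z)}2.\tag{5}
$$
There are finitely many configurations, so repeating this step eventually stops. ∎

## 5. The hierarchy

Let $c_{\min}$ and $c_{\max}$ be the smallest and largest capacities of $G$. Each node $C$ will carry a positive weighting $\mu_C$ on $C$ and a *scale* $\beta_C>0$. At the root, put $\beta_V=c_{\min}/n$ and $\mu_V(v)=\beta_V$ for all $v$.

A singleton is a leaf. A node $C$ with $|C|\ge2$ is processed as follows.

1. Let $H_C$ be $G[C]$ with capacities
$$
c_C(e)=\begin{cases}0&\text{if }c(e)\le\beta_C/n,\\ \min\{c(e),\,n^3\beta_C\}&\text{otherwise.}\end{cases}
$$
2. Apply Lemma 8 to $H_C$ and $\mu_C$. Put $t=1$ unless there is a shattered part. Define the *added mass*
$$\sigma_C=a+t\,b.$$
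3. The children of $C$ are the light parts of $P$, together with $Y$ if it is boosted, or the parts of $Q$ if $Y$ is shattered.
4. For each child $X$, let $\mu_X$ be the restriction of $\mu_C+\sigma_C$ to $X$. Put $\beta_X=(1+\varepsilon)\beta_C$ if $X$ is the boosted child, and $\beta_X=\beta_C$ otherwise.

Step 1 is what makes the final bound independent of the capacities.

For a child $X$, put $\tau(X)=t$ if $X$ is a part of $Q$, and $\tau(X)=1$ otherwise. Define the potential
$$\rho(X)=\frac{|X|\cdot|\mu_X|}{\beta_X}.$$

**Lemma 9.** The following hold for every node $X$.

1. $\mu_X(v)\ge\beta_X$ for all $v\in X$.
2. $1\le\rho(X)\le n^2$. The sum of $\tau$ over the non-root, non-boosted nodes on the path from the root to $X$ is at most $\log_{4/3}n^2$.
3. $\delta_G(X)\le2|\mu_X|$.
4. $X$ has depth $O(\log(nc_{\max}/c_{\min}))$. In particular, the construction terminates.

*Proof.* (1) This holds at the root, and weights never decrease. When the scale is multiplied by $1+\varepsilon$, each weight in the boosted child is multiplied by at least $1+\varepsilon$.

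(2) The root has $\rho=n^2$, and part 1 gives $\rho\ge1$ everywhere. Let $X$ be a child of $C$, and put $M=|\mu_C|$. Recall that $|a|+|b|\le\varepsilon M$.

* If $X$ is boosted, then $|\mu_X|\le(1+\varepsilon)M$. Hence $\rho(X)\le\rho(C)$.
* If $X$ is a light part of $P$, then $|\mu_X|\le\frac23M+|a|\le\frac34M$. Hence $\rho(X)\le\frac34\rho(C)$.
* If $X$ is a part of $Q$, then $|\mu_X|\le(1+\varepsilon t)M$ and $|X|\le2^{-t}|C|$. Hence $\rho(X)\le\left(\frac{1+\varepsilon}2\right)^t\rho(C)\le\left(\frac34\right)^t\rho(C)$.

So $\rho$ never increases, and it is multiplied by at most $(3/4)^{\tau(X)}$ at each non-boosted node $X$. This proves part 2.

(3) Fix $v\in X$. For an edge $e$ from $v$ to $V\setminus X$, let $A=A(e)$ be the lowest ancestor of $X$ containing both ends of $e$. The ends lie in different children of $A$, so $c_A(e)$ is one of the terms in $\sigma_A(v)$. By part 2,
$$|\sigma_A|\le t\varepsilon|\mu_A|\le(\log_2n)\,\varepsilon n^2\beta_A<n^3\beta_A .$$
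Therefore $c_A(e)$ is either $c(e)$ or $0$.

The edges at $v$ with $c_{A(e)}(e)=c(e)$ have each been added to $\mu_X(v)$, so their total capacity is at most $\mu_X(v)$. Each of the others has capacity at most $\beta_{A(e)}/n\le\beta_X/n$, so their total is at most $\beta_X\le\mu_X(v)$. Now sum over $v\in X$.

(4) Suppose $\beta_C\ge nc_{\max}$. Then all capacities in $H_C$ are zero. If $C$ has a boosted child $Y$, anchoring gives $\operatorname{cost}_d(b,z)=0$ for every $d\in\mathcal D$ and every near-median $z$. Since $b$ is positive on $Y$, this is impossible for a cut pseudometric separating two vertices of $Y$. So $Y$ is a singleton.

Thus a path from the root contains $O(\log(nc_{\max}/c_{\min}))$ boosted nodes. By part 2, it contains $O(\log n)$ other nodes. ∎

The next lemma bounds the total cost of all added mass.

**Lemma 10.** Let $d\in\mathcal D$. For each non-leaf node $C$, let $z_C$ be any near-median of $\mu_C$ for $d$. Then
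$$\sum_C\operatorname{cost}_d(\sigma_C,z_C)=O(\kappa\log n)\cdot\operatorname{vol}_G(d).$$

*Proof.* Fix one end of each edge $e$, and write $d(e)$ for the distance between its ends. If $C$ contains both ends, let $C^e$ be the child of $C$ containing the fixed end. If both ends lie in the heavy part $Y$, then $\tau(C^e)=t$. By Lemma 8,
$$
\operatorname{cost}_d(\sigma_C,z_C)\le\kappa'\Bigl(\operatorname{vol}_{H_C}(d)+t\operatorname{vol}_{H_C[Y]}(d)\Bigr)\le2\kappa'\sum_{e\subseteq C}\tau(C^e)\,c_C(e)\,d(e).
$$
It therefore suffices to show that every edge $e$ satisfies
$$
\sum_{C\supseteq e}\tau(C^e)\,c_C(e)=O(\log n)\cdot c(e).\tag{6}
$$

The nodes $C^e$ lie on one path from the root. By Lemma 9(2) and $c_C(e)\le c(e)$, the terms in which $C^e$ is not boosted sum to at most $c(e)\log_{4/3}n^2$.

In the remaining terms, $\tau(C^e)=1$ and the scales $\beta_C$ form a geometric progression with ratio $1+\varepsilon$. There are three ranges.

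* Terms with $\beta_C\ge nc(e)$ are zero.
* There are $O(\log n)$ terms with $c(e)/n^3\le\beta_C<nc(e)$, and each is at most $c(e)$.
* Terms with $\beta_C<c(e)/n^3$ are at most $n^3\beta_C$, so they sum to at most $\frac{1+\varepsilon}{\varepsilon}c(e)=13c(e)$.

This proves (6). ∎

## 6. Proof of Theorems 1 and 2

Fix $d\in\mathcal D$. We choose the points $z_X$ from the top down. At the root, let $z_V$ minimize $\operatorname{cost}_d(\mu_V,\cdot)$. At any other node $X$, let $z_X$ be a *lazy median*, that is, a minimizer over $x\in V$ of
$$
\operatorname{cost}_d(\mu_X,x)+\frac{|\mu_X|}6\,d(x,z_{p(X)}).\tag{7}
$$
If $X=\{v\}$, the triangle inequality shows that $v$ is a minimizer, and we take $z_X=v$.

**Each $z_X$ is a near-median of $\mu_X$.** This is clear at the root. At any other node, comparing $z_X$ with an arbitrary $x$ in (7) gives
$$
\operatorname{cost}_d(\mu_X,z_X)-\operatorname{cost}_d(\mu_X,x)\le\frac{|\mu_X|}6\bigl(d(x,z_{p(X)})-d(z_X,z_{p(X)})\bigr)\le\frac{|\mu_X|}6\,d(x,z_X).
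$$

**The movements telescope.** Let $X$ be a child of $C$. Comparing $z_X$ with $x=z_C$ in (7) gives
$$
\frac{|\mu_X|}6\,d(z_X,z_C)\le\operatorname{cost}_d(\mu_X,z_C)-\operatorname{cost}_d(\mu_X,z_X).
$$
The weightings of the children of $C$ sum to $\mu_C+\sigma_C$. Hence
$$
\frac16\sum_{X:\,p(X)=C}|\mu_X|\,d(z_X,z_C)\le\operatorname{cost}_d(\sigma_C,z_C)+\operatorname{cost}_d(\mu_C,z_C)-\sum_{X:\,p(X)=C}\operatorname{cost}_d(\mu_X,z_X).
$$
Sum this over all non-leaf nodes $C$. The terms $\operatorname{cost}_d(\mu_X,z_X)$ cancel, except at the root and at the leaves, where they are zero in the case of the leaves. By Lemma 9(3),
$$
\sum_{X\ne\text{root}}\delta_G(X)\,d(z_X,z_{p(X)})\le12\Bigl(\operatorname{cost}_d(\mu_V,z_V)+\sum_C\operatorname{cost}_d(\sigma_C,z_C)\Bigr).
$$

Since $G$ is connected, all distances are at most $\operatorname{vol}_G(d)/c_{\min}$. Since $|\mu_V|=c_{\min}$, it follows that $\operatorname{cost}_d(\mu_V,z_V)\le\operatorname{vol}_G(d)$. Lemma 10 bounds the remaining sum.

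Thus (1) holds with $q=O(\kappa\log n)$. By Lemma 4, the three values of $\kappa$ in Lemma 5 give the three quality bounds in Theorems 1 and 2.

**Running time.** In settings (b) and (c), each step of the local search in Lemma 8 takes polynomial time. At a node $C$, initially $\Phi\le n^2\beta_C$. Every nonzero value of $a$ or $b$ is at least $\beta_C/(12n^2)$, by the definition of $c_C$ and Lemma 9(1). So by (5) the search takes $O(n^4)$ steps.

By Lemma 9(4), the hierarchy has polynomial depth and polynomially many nodes. The weights and scales have polynomial bit length, because each level multiplies their common denominator by at most $12$. The lazy medians are used only in the analysis. This completes the proof. ∎

## 7. Proof of Proposition 3

We use the diamond graphs, which also give the analogous lower bound for distances [GNRS]. The graph $G_0$ is one edge between terminals $s$ and $s'$. The graph $G_{j+1}$ is a four-cycle $s,x,s',y$ with each edge replaced by a copy of $G_j$. Thus $G_j$ is series-parallel and has $2^j$ edge-disjoint paths between its terminals. For $j\ge1$ it has $n\le4^j$ vertices.

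A family of vertex sets is *cross-free* if, for any two members $S,S'$, one of $S\cap S'$, $S\setminus S'$, $S'\setminus S$ and the complement of $S\cup S'$ is empty. For a demand $D$, let $D[S]$ be the total demand separated by $S$.

**Claim.** For every cross-free family $\mathcal F$ on $V(G_j)$, there are a demand $D$ and a set $U$ with $s\in U$ and $s'\notin U$ such that
$$\delta(U)=2^j,\qquad D[U]\ge(1+j/2)\,2^j,\qquad D[S]\le\delta(S)\ \text{ for all }S\in\mathcal F.$$

*Proof.* For $j=0$, take one unit of demand between the terminals.

Consider $G_{j+1}$. Since $\mathcal F$ is cross-free, its members cannot induce both bipartitions $\{s,x\}\mid\{y,s'\}$ and $\{s,y\}\mid\{x,s'\}$. By symmetry, assume that no member induces the first.

Apply induction to the copies on $sy$ and $xs'$, with the restrictions of $\mathcal F$. This gives $(D_1,U_1)$ with $s\in U_1$, $y\notin U_1$, and $(D_2,U_2)$ with $x\in U_2$, $s'\notin U_2$. Let $U$ be the union of $U_1$, $U_2$ and the whole copy on $sx$. Let $D$ be $D_1+D_2$ plus $2^j$ units between $s$ and $s'$. Then $\delta(U)=2^{j+1}$, and
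$$D[U]\ge2(1+j/2)2^j+2^j=\bigl(1+(j+1)/2\bigr)2^{j+1}.$$

Let $S\in\mathcal F$. The edges cut by $S$ in the two chosen copies pay for $D_1[S]+D_2[S]$. If $S$ separates $s$ from $s'$, then by our assumption it also separates $s$ from $x$, or $y$ from $s'$. It then cuts at least $2^j$ edges in one of the other two copies, and these pay for the new demand. ∎

Now let $T$ have cut quality $q$ for $G_j$. The edges of $T$ induce a cross-free family on $V(G_j)$. An edge inducing $S$ has capacity at least $\operatorname{mincut}_T(S)\ge\delta(S)$. So the demand $D$ of the claim is routable in $T$, and
$$(1+j/2)\,2^j\le D[U]\le\operatorname{mincut}_T(U)\le q\,2^j.$$
Hence $q\ge1+j/2\ge1+\frac14\log_2n$. ∎

## 8. An application and what remains open

In *maximum weight all-or-nothing flow*, we are given weighted unit requests and seek a fractionally routable subset of maximum weight. The single-tree argument of [NSX] now applies to every sufficiently connected graph.

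**Corollary 11.** Let $q=O(\log n\log\log n)$ be an integer upper bound on the quality in Theorem 2. On graphs whose minimum cut is at least $q$, maximum weight all-or-nothing flow has a polynomial-time $32q$-approximation that respects all capacities.

*Proof.* Replace each tree capacity $\delta_G(X)$ by $\lfloor\delta_G(X)/q\rfloor$, which is at least $\delta_G(X)/(2q)$. Any set of requests routable in the new tree is routable in $G$. An optimal solution in $G$ exceeds the new capacities by a factor of at most $2q$.

Chekuri, Mydlarz and Shepherd [CMS] show that, in a tree with integer capacities, a set of unit requests exceeding the capacities by a factor of at most $k$ can be partitioned into $4k$ routable sets. They also give a $4$-approximation for the weighted problem on such trees. Combining these results with $k=2q$ proves the corollary. ∎

The worst-case cut quality of a single tree is therefore $\Theta(\log n)$. The same holds for flow quality in every proper minor-closed class containing the series-parallel graphs.

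Two gaps of a factor $\log\log n$ remain in general graphs. Theorem 1 uses exact sparse cuts, and we do not obtain cut quality $O(\log n)$ in polynomial time. We also do not know whether flow quality $O(\log n)$ is always possible. In both cases the only loss in our proof is the value of $\kappa$ in Lemma 5(b).
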